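# Approximating mean-payoff games with partial observation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a mean-payoff game with partial observation, a controller must guarantee a long-run average payoff against an adversary who moves a hidden state. The multidimensional worst-case objectives studied by Clemente and Raskin are the special case where the hidden part of the state never changes. In general, the threshold problem has been known to be undecidable since 2010.

We show that the value can nevertheless be computed to any precision, together with a near-optimal finite-memory controller. No assumption is made on the game or its observations. The result follows from a computable bound on the horizon over which the controller has to plan. As applications, we solve a beyond worst-case problem with hidden state, and we approximate the optimal regret of every finite-state online problem.

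## I. Introduction

In a mean-payoff game, a controller must keep the long-run average payoff above a threshold whatever its adversary does. Clemente and Raskin [1], building on Bruyère *et al.* [2], showed how to give such a guarantee in several dimensions while also optimizing an expectation. Their controller observes the whole state. Yet a multidimensional guarantee is already a question about hidden information. It is the game in which the adversary secretly picks one dimension at the start and never changes it.

Controllers usually face hidden state that keeps changing, and then both halves of the beyond worst-case problem run into undecidability. The optimal expected mean payoff cannot even be approximated [3]. The worst-case threshold problem is undecidable, as shown by Degorre *et al.* [4]. Later work has therefore turned to decidable subclasses [5] and to substitute objectives [6].

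This leaves the question that matters most for synthesis: can one compute a controller whose worst-case guarantee is optimal up to a given error? We show that one always can.

### A. Contributions

First, we prove that the value of every mean-payoff game with partial observation can be approximated, and that a near-optimal finite-memory strategy can be computed (Theorem 1). Controller may plan $T$ steps ahead, then forget everything except the set of possible states, and repeat. This gives easy lower bounds on the value. We prove a *computable* rate at which they converge, independent of the weights.

Second, we prove the scaling theorem behind this rate (Theorem 2). It says that an invariant which Controller can maintain at an arbitrarily large scale can almost be maintained at a computable one.

Third, we apply the result to multidimensional and beyond worst-case synthesis with hidden state, and to the regret and competitive ratio of online problems (Corollaries 1–3).

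### B. Related works

Multidimensional games with perfect information are solved in [7]. Recent fast algorithms for mean-payoff games, such as [8], apply to finite perfect-information arenas, whereas the perfect-information unfolding of our games is infinite. With partial observation, energy games are decidable for a fixed initial credit and undecidable for an unknown one [4]. The fixed-credit problem is Ackermann-complete [9].

The closest positive result is the approximate comparison of distance automata by Colcombet and Daviaud [10]. It concerns a single player choosing a word, and it factorizes that word after it has been completed. In a game the word is built by two opponents, one letter at a time. Akian, Gaubert and Marchesini [11] approximate two-player growth rates of matrix products under a strict positivity assumption. Our difficulty is that no such contraction is available. To our knowledge, approximability was open for general games with partial observation.

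We borrow several ideas. Treating large and small quantities separately, by induction on the dimension, goes back to Rackoff [12]. Sup-convolution and the freezing of a gradient come from viscosity solutions and homogenization [13], [14]. Lemma 1 combines ordinal labels in the style of [15] with the well-quasi-order argument of [4].

### C. Illustrating example

A machine has a hidden type, 0 or 1. Action $a_i$ earns 1 if the type is $i$, and 0 otherwise. Controller observes nothing, so she tracks the least total payoff $x_i$ compatible with each type $i$. Action $a_i$ increments $x_i$. This is a two-dimensional mean-payoff game, and only the frequencies of the actions matter.

Now add a maintenance action $r$, which earns nothing and lets the adversary change the type. It replaces both $x_0$ and $x_1$ by $\min(x_0,x_1)$. The schedules $(a_0a_1rr)^\omega$ and $(a_0ra_1r)^\omega$ have the same frequencies, but they guarantee $1/4$ and $0$ respectively. So linear programs over frequencies, as in [1], no longer describe the payoff. Moreover, $x_0-x_1$ is unbounded, so the vector $x$ cannot be stored in finite memory.

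### D. Structure of the paper

Sec. II gives the definitions. Sec. III derives the main theorem from the scaling theorem, which is proved in Sec. IV. Sec. V contains the applications, and Sec. VI concludes.

## II. Preliminaries

### A. Games with partial observation

A *game* is a tuple $\mathcal G=(Q,A,O,\Delta,w)$. It has finite sets of states, actions and observations, transitions $\Delta\subseteq Q\times A\times O\times Q$, and weights $w:\Delta\to\mathbb Z$. For every state and action there is at least one transition. Let $W\ge1$ bound the absolute values of the weights, and let $|\mathcal G|=|Q|+|A|+|O|$.

A *belief* is a nonempty set $S\subseteq Q$. After action $a$ and observation $o$ it becomes
$$\{q' : (q,a,o,q')\in\Delta \text{ for some } q\in S\}.$$
A *strategy* is a function $\sigma:O^*\to A$. A path of transitions $(q_t,a_t,o_t,q_{t+1})$ is *consistent* with $\sigma$ if $a_t=\sigma(o_0\cdots o_{t-1})$ for all $t$. The mean payoff $\mathsf{MP}(\pi)$ of an infinite path is the limit inferior of the average weights of its prefixes. The *value* of $S$ is
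$$\mathrm{val}(S)=\sup_\sigma\inf_\pi \mathsf{MP}(\pi),$$
where $\pi$ ranges over the consistent paths starting in $S$. Randomization does not help with a guarantee on all paths.

### B. Block strategies

A family $\mathcal W$ of beliefs is *$(T,\nu)$-closed* if from every $S\in\mathcal W$ some strategy ensures two things:

- every consistent path of length $T$ has weight at least $\nu T$;
- every belief that can arise after $T$ steps is in $\mathcal W$.

Let $\mathrm{val}_T(S)$ be the largest $\nu$ such that $S$ belongs to a $(T,\nu)$-closed family. It is computable by exhaustive search. Restarting these strategies every $T$ steps gives a finite-memory *block strategy* with mean payoff at least $\mathrm{val}_T(S)$ on all paths.

## III. Worst-case synthesis

**Theorem 1.** *Given $|\mathcal G|$ and a rational $\varepsilon\in(0,1]$, one can compute $T_0$ such that, for all $T\ge T_0$ and all beliefs $S$,*
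$$\mathrm{val}_T(S)\le \mathrm{val}(S)\le \mathrm{val}_T(S)+\varepsilon W .$$
*Hence the value can be approximated to any precision, and a finite-memory strategy achieving the approximation can be computed.*

### A. Finite-memory synthesis

We first turn a guarantee on infinite paths into a guarantee on all prefixes.

**Lemma 1.** *Let $\nu<\mathrm{val}(S)$ be rational. There are a finite-memory strategy and a constant $C$ such that every consistent path of length $t$ from $S$ has weight at least $\nu t-C$.*

*Proof.* Subtract $\nu$ from the weights and rescale them to integers. Fix $\sigma$ with positive mean payoff on all consistent paths from $S$. Consider the graph whose nodes are the pairs $(\omega,q)$, where $\omega$ is a possible observation history and $q$ is in the belief after $\omega$. Its edges are the transitions consistent with $\sigma$.

For a set $U$ of nodes, the *deficit* of a node in $U$ is the supremum of $-w(\pi)$ over the finite paths $\pi$ that start at that node and stay in $U$. If $U$ is nonempty, some node has finite deficit. Otherwise we could concatenate infinitely many paths of negative weight, contradicting the choice of $\sigma$. A successor in $U$ of a node of finite deficit also has finite deficit.

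Starting from the set of all nodes, remove the nodes of finite deficit, and repeat transfinitely. Label each node by $(\alpha,e)$, where $\alpha$ is the stage at which it is removed and $e\in\mathbb N$ is its deficit at that stage. Along an edge of weight $c$ from label $(\alpha,e)$ to label $(\alpha',e')$,
$$\alpha'<\alpha,\qquad\text{or}\qquad \alpha'=\alpha \text{ and } e'\le e+c. \tag{1}$$

Labels are well-ordered lexicographically. Each history gives a vector of labels indexed by its belief. By Dickson's lemma for well-orders, each belief has finitely many minimal such vectors. Choose one history for each of them.

The new strategy keeps a chosen history $\omega$ in memory and plays $\sigma(\omega)$. After observing $o$, it moves to a chosen history whose vector is at most that of $\omega o$. It starts from a chosen history whose vector is at most that of the empty history.

Lowering $(\alpha',e')$ preserves (1), so (1) holds along every consistent path. Only finitely many labels occur. Thus $\alpha$ drops a bounded number of times, and between two drops the weight is at least minus the largest $e$. ∎

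The lemma gives no bound on $C$. The rest of the proof removes the dependence on $C$.

### B. Register games

The induction needs a more general model. A *register game* has finitely many *modes* and a number $k\ge1$ of *banks*. Each mode has finitely many *registers*, partitioned into $k$ nonempty banks. A *configuration* $x$ is a mode together with a real value $x_q$ for each of its registers.

In each mode Controller has finitely many actions, and for each action Adversary has finitely many answers. Choosing an action that has no answer ends the play. A triple of mode, action and answer is a *move*. It has a target mode and an update
$$F(x)_{q'}=\min_{q\in P(q')}\big(x_q+c(q,q')\big).$$
Here $P(q')$ is a nonempty set of registers from the same bank as $q'$, and $|c(q,q')|\le1$.

The *size* of the game is the maximum of the number of modes, the number of moves, and the number of registers in a mode. Its *dimension* is the largest number of registers in a mode, minus $k$. We use the following notation.

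- $Kx$ multiplies all values by $K$. For $u\in\mathbb R^k$, $x+u$ adds $u_i$ to all values in bank $i$.
- $\ell(x)\in\mathbb R^k$ is the vector of bank minima.
- The *width* of a bank is its maximum minus its minimum, and $\mathrm{span}(x)$ is the sum of the widths.
- $\mathrm{Box}(x,r)$ is the set of configurations, in any mode, whose values in each bank $i$ lie within $r$ of the interval spanned by bank $i$ of $x$.

Updates are 1-Lipschitz for the supremum norm, and $F(x+u)=F(x)+u$. Every value of $F(x)$ is within 1 of a value in the same bank of $x$. So a play from $x$ stays in $\mathrm{Box}(x,t)$ for $t$ steps, and the span grows by at most $2k$ per step.

A *potential* $h$ is a real function on configurations. It is *$L$-Lipschitz* if it is so on each mode, for the supremum norm. It is *$\lambda$-stable* at $x$ if some action ensures $h(F(x))\ge h(x)-\lambda$ for all answers. We write
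$$h_K(x)=h(Kx)/K .$$
With $\lambda$ understood, Controller *holds* a potential $g$ for $T$ steps from $x$ with *loss* $E$ if she has a strategy ensuring
$$g(x_t)\ge g(x)-\lambda t-E\qquad\text{for all } t\le T .$$

Stability of $h$ does not imply stability of $h_K$. The next theorem says that it survives on average, over a horizon that does not depend on $K$.

**Theorem 2 (Scaling).** *Given $m\ge0$, $N\ge1$ and a rational $\varepsilon\in(0,1]$, one can compute a power of two $b\ge2$ and an integer $T_0$ with the following property. Consider:*

- *a register game of size at most $N$ and dimension at most $m$;*
- *an $N$-Lipschitz potential $h$ and a rate $\lambda\in[0,N]$;*
- *$K\in\{1,b,b^2,\dots\}$ and an integer $T\ge T_0$;*
- *a configuration $x$ with $\mathrm{span}(x)\le NT$.*

*If $h$ is $\lambda$-stable on $K\cdot\mathrm{Box}(x,2T)$, then Controller can hold $h_K$ for $T$ steps from $x$ with loss $\varepsilon T$.*

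### C. Bounding the horizon

*Proof of Theorem 1.* The first inequality was noted in Sec. II-B. For the second we may assume $\mathrm{val}(S)>-W$. Take a rational $\nu$ with $-W\le\nu<\mathrm{val}(S)$, and let $w'=(w-\nu)/2W\in[-1,1]$.

Build a register game with one bank. Its modes are the beliefs, and the registers of a belief are its states. The answers to $a$ are the observations $o$ giving a nonempty belief. The update is
$$F(x)_{q'}=\min_q\big(x_q+w'(q,a,o,q')\big),$$
the minimum being over the transitions that exist. Starting from the zero vector, $\min x_t$ is the least $w'$-weight of a path compatible with the first $t$ rounds. Define
$$h(x)=\sup_\sigma\ \inf_{q,\pi}\ \big(x_q+w'(\pi)\big),$$
where $q$ ranges over the registers of $x$, and $\pi$ over the finite consistent paths from $q$, including the empty one.

Whether $h(x)>-\infty$ depends only on the mode. Let $\mathcal W$ be the set of modes where it does. By Lemma 1, $S\in\mathcal W$. On $\mathcal W$ the function $h$ is 1-Lipschitz, and for some constant $C$,
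$$\min x-C\le h(x)\le\min x .$$

If $\sigma$ achieves $h(x)-\gamma$, then after its first action and any answer, its continuation achieves at least $h(x)-\gamma$. There are finitely many actions, so one action works for all $\gamma>0$. Hence $h$ is 0-stable everywhere in the game restricted to $\mathcal W$, where we delete the actions that can leave $\mathcal W$.

The size and dimension of this game are bounded in terms of $|\mathcal G|$. Apply Theorem 2 with precision $\varepsilon/4$. The resulting $b$ and $T_0$ depend only on $|\mathcal G|$ and $\varepsilon$. For $T\ge T_0$, choose a power $K$ of $b$ with $C/K\le\varepsilon T/4$. From the zero vector in any mode of $\mathcal W$, Controller can stay in $\mathcal W$ and ensure
$$\min x_T\ \ge\ h_K(x_T)\ \ge\ h_K(0)-\varepsilon T/4\ \ge\ -\varepsilon T/2 .$$
Thus $\mathcal W$ is $(T,\nu-\varepsilon W)$-closed. Let $\nu$ tend to $\mathrm{val}(S)$. ∎

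## IV. Scaling a potential

We prove Theorem 2 by induction on $m$. Fix $m$, and if $m>0$ assume the theorem for $m-1$. There are three steps.

1. A large gap inside a bank lowers the dimension (Lemma 3).
2. This lets us handle potentials that are linear under translations of the banks (Lemma 4).
3. A general potential can be replaced locally by a linear one (Sec. IV-D).

The conclusion of Theorem 2 is preserved if we increase $T_0$ or replace $b$ by one of its powers. Since all bases are powers of two, any two of them have a common power.

### A. Phases

Define the *clock* of a play at time $t$ as $(2N+1)t-\mathrm{span}(x_t)$. It advances by at least 1 at each step. If $\mathrm{span}(x)\le NT$, it advances by at most $4NT$ during the first $T$ steps from $x$, and the span stays at most $3NT$.

A *phase* for a potential $g$ from $y$, of *order* $\tau$ and *tolerance* $\eta$, is a strategy with a rule that stops it after at least one and at most $\tau$ steps, such that:

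- **(P1)** $g(y_t)\ge g(y)-\lambda t-\eta\tau$ at all times up to and including the stop;
- **(P2)** at the stop, either the clock has advanced by at least $\tau$, or $g(y_t)\ge g(y)-\lambda t$.

**Lemma 2.** *Let $\mathrm{span}(x)\le NT$. Suppose that every configuration reachable from $x$ in fewer than $T$ steps has a phase for $g$ of tolerance $\eta$ and order at most $T$. Then Controller can hold $g$ for $T$ steps from $x$ with loss $5N\eta T$.*

*Proof.* Play phases one after another. A completed phase loses at most $\eta$ times its clock advance, so completed phases lose at most $4N\eta T$ in total. The current phase loses at most $\eta T$. ∎

### B. Across a gap

**Lemma 3.** *Given $N$, $M$ and $\eta$, one can compute $b$ and $\tau_0$ with the following property. Let the game, $h$, $\lambda$ and $K$ be as in Theorem 2. Suppose that $\tau\ge\tau_0$, that*
$$6N\tau\le\mathrm{span}(y)\le M\tau,$$
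*and that $h$ is $\lambda$-stable on $K\cdot\mathrm{Box}(y,2\tau)$. Then there is a phase for $h_K$ from $y$ of order $\tau$ and tolerance $\eta$, which always advances the clock by at least $\tau$.*

*Proof.* If $m=0$ all spans are zero and there is nothing to prove. Otherwise some bank $i$ of $y$ has two consecutive values at distance at least $6\tau$. Colour its registers *low* or *high* according to their side of this gap.

We build a game with $k+1$ banks. Its modes are the old modes with a colouring of bank $i$ that uses both colours, and each colour forms a bank. In a move, a register $q'$ of bank $i$ is coloured low if $P(q')$ contains a low register. In that case we delete the high registers from $P(q')$. Otherwise $q'$ is coloured high.

If only one colour would remain, we redirect the move to a fresh *frozen* mode. This mode keeps the registers, banks and values of the source, and has a single action with no answer. Let $\tilde h=h$ on coloured modes. On the frozen mode of a move with original update $F$, let $\tilde h(z)=h(F(z))$.

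The new game has dimension at most $m-1$ and size at most $N2^{N+1}$, and $\tilde h$ is $N$-Lipschitz. Consider $K\cdot\mathrm{Box}(y,2\tau)$ in the new game. There, low and high values differ by at least $2K\tau\ge2$, so deleting high registers does not change any minimum. Hence $\tilde h$ is $\lambda$-stable on this set. For the same reason, plays of length at most $\tau$ from $y$ agree in the two games until a frozen mode is entered.

Theorem 2 for $m-1$, with parameter $\max(N2^{N+1},M)$, lets Controller hold $\tilde h_K$ for $\tau$ steps with loss $\eta\tau/2$. Stop after $\tau$ steps or on entering a frozen mode. In the latter case, $F(Kz)$ and $KF(z)$ are at distance at most $2K$, so
$$|\tilde h_K(z)-h_K(F(z))|\le2N.$$
This is at most $\eta\tau/2$ for large $\tau$, which proves (P1).

If the phase lasts $\tau$ steps, the clock advances by at least $\tau$. If it enters a frozen mode at time $t$, one side of the gap has disappeared. Then $\mathrm{span}(y_t)\le\mathrm{span}(y)-6\tau+2Nt$, and the clock has again advanced by at least $\tau$. ∎

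### C. Linear potentials

Call $h$ *linear* if there is $p\in\mathbb R^k$ with $h(x+u)=h(x)+p\cdot u$ for all $x$ and $u$. No condition is put on how $h$ depends on the differences inside a bank. For linear $h$, stability is invariant under translations, and for all $K',R>0$,
$$h_{K'}(y)=p\cdot\ell(y)+R\,h_{K'R}\big((y-\ell(y))/R\big). \tag{2}$$

**Lemma 4.** *Theorem 2 holds in dimension $m$ for linear potentials.*

Controller will use different magnifications at different spans. At small spans she uses one that can be held for a direct reason, and at large spans she uses $K$. She passes between them where $h$ looks the same at two different scales.

*Proof.* We use a second induction, on the number of modes, for all $N$ and $\varepsilon$ at once. Add a constant to $h$ so that $\min_s h(s,0)=0$, where $s$ ranges over the modes. Let $D=\max_s h(s,0)$.

*Constants.* Put $\eta=\varepsilon/20N$. Choose $b_0$ and $\tau_*$ suitable for Lemma 3 with parameters $(N,12N,\eta)$. If there are several modes, make them also suitable for the present lemma with fewer modes and parameters $(6N,\eta)$. Set
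$$R_j=6N\tau_*b_0^{\,j},\qquad D_0=20N^3\tau_*,\qquad \delta=\eta/(12Nb_0).$$

For $\rho\ge D$, $\rho>0$, restrict $h_\rho$ to the configurations with all values in $[0,2]$. This function is $N$-Lipschitz and bounded by $2N+1$. Round its values on a grid of mesh at most $\delta/4N$ down to multiples of $\delta/2$, and call the result the *type* of $\rho$. There is a computable bound $\Gamma$ on the number of types. Two scales of the same type give functions that differ by at most $\delta$.

Let $b=b_0^{\Gamma!}$, and let $i_*$ be least with $R_{i_*}\ge D_0b$. Put
$$J=i_*+\Gamma(\Gamma+1)\Gamma!,\qquad T_0=\lceil 8R_J/\varepsilon\rceil .$$
Now let $K$, $T$ and $x$ be as in Theorem 2. Let $K_0$ be the largest power of $b$ not exceeding $K$ such that $K_0=1$ or $D/K_0\ge D_0$.

*Step 1: linking $K_0$ to $K$.* We claim that there are powers $K_0\le K_1\le\dots\le K_J=K$ of $b_0$ such that, for all $j<J$,
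$$|h_{K_j}(y)-h_{K_{j+1}}(y)|\le\delta R_{j+1}\qquad\text{whenever }\mathrm{span}(y)\le2R_{j+1}. \tag{3}$$

This is trivial if $K_0=K$. Otherwise $D<D_0bK_0$ by maximality. So the scale $\rho_i=K_0R_i$ has a type for every $i\ge i_*$, which we call the type of $i$.

Let $I=J+\log_{b_0}(K/K_0)$, and note that $\Gamma!$ divides $I-J$. Call an increasing sequence from $0$ to $I$ *admissible* if it begins with $0,1,\dots,i_*$ and, for any two consecutive terms $i<i'$ with $i\ge i_*$, the types of $i+1$ and $i'$ agree. The sequence $0,1,\dots,I$ is admissible. If two terms after $i_*$ have the same type, we may delete the first of them and all terms between them, and the sequence stays admissible.

Suppose more than $J-i_*$ terms follow $i_*$. They contain $\Gamma\cdot\Gamma!$ disjoint blocks of $\Gamma+1$ consecutive terms. Each block permits a deletion of some length $d\le\Gamma$, and some $d$ occurs in at least $\Gamma!$ blocks. So we can delete exactly $\Gamma!$ terms. Repeating this, we reach an admissible sequence $i_0,\dots,i_J$.

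Put $K_j=\rho_{i_j}/R_j=K_0b_0^{\,i_j-j}$. For $j<i_*$ we have $K_j=K_{j+1}$. For $j\ge i_*$, the scales $K_jR_{j+1}$ and $K_{j+1}R_{j+1}$ have the same type. Now (3) follows from (2) with $R=R_{j+1}$.

*Step 2: a combined potential.* The *level* $j(y)$ is the largest $j\le J$ with $R_j\le\mathrm{span}(y)$, or $0$ if there is none. Let
$$H(y)=h_{K_{j(y)}}(y).$$
Summing (3) gives $|H-h_K|\le2\delta R_J$ everywhere.

Let $y$ be reachable from $x$ in fewer than $T$ steps, and let $\tau\le T/2$. Then $h$ is $\lambda$-stable on $K_j\cdot\mathrm{Box}(y,2\tau)$ for every $j$. Indeed, in this set a bank has width at most $K$ times the sum of $4T$ and its width in $x$. So each of its configurations can be translated into $K\cdot\mathrm{Box}(x,2T)$.

We now give a phase for $H$ from $y$, of tolerance $2\eta$.

*Step 3: large span.* Suppose $\mathrm{span}(y)\ge R_0$. Let $j=j(y)$ and $\tau=\lfloor\mathrm{span}(y)/6N\rfloor$. Then
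$$\tau_*\le\tau\le T/2,\qquad 6N\tau\le\mathrm{span}(y)\le12N\tau.$$
Use the phase for $h_{K_j}$ given by Lemma 3.

During this phase the span grows by a factor of at most $4/3$. So the level stays at most $j+1$, and if $j<J$ the span stays below $2R_{j+1}$. By (3), every configuration $z$ of the phase satisfies
$$|H(z)-h_{K_j}(z)|\le\max(\delta R_{j+1},2\delta R_j)\le\delta b_0\,\mathrm{span}(y)\le\eta\tau .$$
The second term of the maximum covers drops to any lower level. The clock advances by at least $\tau$, so this is a phase for $H$ of tolerance $2\eta$.

*Step 4: small span.* Suppose $\mathrm{span}(y)<R_0$. For $\tau_*$ steps the span stays below $R_1$, so $H=h_{K_0}$ during this time. If $K_0=1$, a single stable action is a phase without loss. This always applies when there is only one mode, since then $D=0$.

Otherwise $D/K_0\ge D_0$. The numbers $h(s,0)/K_0$ then have a gap of length at least $20N^2\tau_*$, which splits the modes into a lower and an upper side. For $z\in\mathrm{Box}(y,2\tau_*+1)$ with mode $s$,
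$$\big|h_{K_0}(z)-h(s,0)/K_0-p\cdot\ell(y)\big|\le9N^2\tau_* .$$
So in this box $h_{K_0}$ is larger on the upper side than on the lower side, by at least $2N^2\tau_*>\lambda$.

Keep only the side containing $y$.

- If it is the upper side, delete every action that has an answer leading to the lower side. Such an action never witnesses stability on $K_0\cdot\mathrm{Box}(y,2\tau_*)$.
- If it is the lower side, delete every answer leading to the upper side.

In both cases $h$ remains $\lambda$-stable on that set, and there are fewer modes. By induction, Controller holds $h_{K_0}$ for $\tau_*$ steps with loss $\eta\tau_*$. In the original game, stop after $\tau_*$ steps or when Adversary gives a deleted answer. In the latter case $h_{K_0}$ is above its initial value. So this is a phase of order $\tau_*$.

By Lemma 2, Controller holds $H$ with loss $10N\eta T$. She therefore holds $h_K$ with loss $10N\eta T+4\delta R_J\le\varepsilon T$. ∎

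### D. General case

*Proof of Theorem 2.* Put
$$\eta=\frac{\varepsilon}{110N^2},\qquad \kappa=\frac{\varepsilon T}{6N^2},\qquad \tau=\Big\lfloor\frac{\eta^2\kappa}{7200N^6}\Big\rfloor,\qquad \beta=72N^3\tau .$$
Then
$$\beta\le\eta^2\kappa/100,\qquad \beta^2/\kappa\le\eta\tau,\qquad 2\tau+3N\kappa\le T. \tag{4}$$
For large $T$ we have $3NT\le M\tau$, with $M$ computable from $N$ and $\varepsilon$. Choose $b$ and $T_0$ so that $b$ and $\tau$ suit both Lemma 3 with parameters $(N,M,\eta)$ and Lemma 4 with parameters $(6N^2,\eta)$.

Write $f=h_K$, and let $|\cdot|$ be the Euclidean norm on $\mathbb R^k$. Define
$$G(z)=\max_{u\in\mathbb R^k}\Big(f(z+u)-\frac{|u|^2}{2\kappa}\Big).$$
Then $G$ is $N$-Lipschitz, $f\le G\le f+N^2\kappa/2$, and every maximizer has $|u|\le2N\kappa$.

We give a phase for $G$, of order $\tau$ and tolerance $11N\eta$, from every $y$ reachable in fewer than $T$ steps. By Lemma 2, Controller can then hold $f$ with loss
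$$55N^2\eta T+N^2\kappa/2\le\varepsilon T.$$
By (4), $h$ is $\lambda$-stable on $K\cdot\mathrm{Box}(y,2\tau+3N\kappa)$.

*Case 1: $\mathrm{span}(y)\ge6N\tau$.* The potential $Z\mapsto KG(Z/K)$ is a maximum of translates of $h$, each lowered by a constant. Updates commute with translations, so this potential is $\lambda$-stable on $K\cdot\mathrm{Box}(y,2\tau)$: play the action that is stable for a maximizing translate. Lemma 3 gives the phase.

*Case 2: $\mathrm{span}(y)<6N\tau$.* We replace $G$ by a linear potential. Let $u_0$ be a maximizer for $G(y)$, and put $p=u_0/\kappa$, so that $|p|\le2N$. For a configuration $z$, let $d(z)=\ell(z)-\ell(y)$. Define
$$g_0(z)=\max_{u}\Big(f(z+u)-\frac{|u_0|^2}{2\kappa}-p\cdot(u-u_0)-\frac{2|u-u_0+d(z)|^2}{\kappa}\Big),$$
$$g(z)=g_0(z)-\eta\,\mathrm{span}(z).$$
In terms of the variable $v=u-u_0+d(z)$,
$$g_0(z)=p\cdot d(z)-\frac{|u_0|^2}{2\kappa}+\max_v\Big(f(z-d(z)+u_0+v)-p\cdot v-\frac{2|v|^2}{\kappa}\Big).$$
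This form shows that $g$ is linear with slope $p$, and $6N^2$-Lipschitz.

Taking $u=u_0$ gives $g_0(y)\ge G(y)$, and hence
$$g(y)\ge G(y)-6N\eta\tau. \tag{5}$$
Let $u$ be a maximizer for $g_0(z)$, let $v$ correspond to it, and write $d=d(z)$. We have
$$\frac{|u|^2}{2\kappa}=\frac{|u_0|^2}{2\kappa}+p\cdot(u-u_0)+\frac{|v-d|^2}{2\kappa},\qquad |v-d|^2\le2|v|^2+2|d|^2 .$$
Using this $u$ in the definition of $G(z)$ gives
$$G(z)\ge g_0(z)+\frac{|v|^2-|d|^2}{\kappa}. \tag{6}$$

Let $B=\mathrm{Box}(y,2\tau+1)$. In $B$, each bank ranges over an interval of length at most $12N\tau$. So $G$ and $g$ vary by at most $\beta$ on each mode of $B$. Also, $\ell$ varies by at most $\beta$ in Euclidean norm over all of $B$.

Call a mode *high* if $G>G(y)$ on all its configurations in $B$. Call it *low* if $g<g(y)-\beta$ on all of them. Call the other modes *live*. The mode of $y$ is live. Freeze every mode that is not live, by replacing its actions with a single action that has no answer.

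**Claim.** *In the resulting game, $Z\mapsto Kg(Z/K)$ is $(\lambda+3N\eta)$-stable on $K\cdot\mathrm{Box}(y,2\tau)$.*

Frozen modes are trivially stable. Let $z\in\mathrm{Box}(y,2\tau)$ have a live mode, and let $u,v,d$ be as in (6). Since the mode is live,
$$G(z)\le G(y)+\beta,\qquad g_0(z)\ge g(z)\ge g(y)-2\beta\ge G(y)-3\beta .$$
By (6), $|v|^2\le4\beta\kappa+\beta^2$, so
$$|v|\le\beta+2\sqrt{\beta\kappa}. \tag{7}$$
In particular $|u|\le|u_0|+|v|+|d|\le3N\kappa$. Therefore $h$ is $\lambda$-stable at $K(z+u)$. Choose an action witnessing this.

Consider any answer, with update $F$, and put $z'=F(Kz)/K\in B$. Then
$$f(z'+u)\ge f(z+u)-\lambda/K.$$
Let $e=\ell(z')-\ell(z)$. Use the same $u$ in the definition of $g_0(z')$, so that $v$ becomes $v+e$. By (4), (7) and $|e|\le\beta$, the quadratic term grows by at most
$$\frac{2(2|v|+|e|)\,|e|}{\kappa}\le\eta|e| .$$

From $z$ to $z'$, the minimum of a bank falls by at most $1/K$, and its maximum rises by at most $1/K$. So the change of the minimum has absolute value at most $3/K$ minus the change of the width. Summing over the banks,
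$$|e|\le 3N/K+\mathrm{span}(z)-\mathrm{span}(z').$$
Together these estimates give $g(z')\ge g(z)-(\lambda+3N\eta)/K$. This proves the claim.

By Lemma 4, Controller can hold $g$ for $\tau$ steps from $y$, at rate $\lambda+3N\eta$ and with loss $\eta\tau$. Stop after $\tau$ steps or on entering a frozen mode.

Throughout the phase, $g\ge g(y)-5N\tau\ge g(y)-\beta$, so no low mode is entered. If a high mode is entered, then $G>G(y)$ at that point. Otherwise the phase lasts $\tau$ steps. This proves (P2). Finally, (4), (5) and (6) give
$$G(y_t)\ \ge\ g(y_t)-\beta^2/\kappa\ \ge\ g(y)-(\lambda+3N\eta)t-2\eta\tau\ \ge\ G(y)-\lambda t-11N\eta\tau,$$
which is (P1). ∎

### E. Complexity

In the recursion that computes $b$ and $T_0$, the parameters passed to a call never depend on values returned by other calls. They grow by an elementary function for each dimension. So the parameters and the recursion depth are bounded by a tower of exponentials of height $O(m)$ over $N+1/\varepsilon$. Each call applies an elementary function to its parameters and to the values returned to it. Hence the algorithm of Theorem 1 runs in primitive recursive time.

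In the other direction, approximation is EXPTIME-hard, because it includes safety games with partial observation [16].

## V. Beyond worst-case and online synthesis

### A. Several objectives

**Corollary 1.** *Let $\mathcal G_1,\dots,\mathcal G_d$ be games with the same actions and observations, each with an initial belief and a rational threshold $\mu_i$. Given $\varepsilon>0$, one can either compute a finite-memory strategy ensuring $\mathsf{MP}\ge\mu_i-\varepsilon$ in every $\mathcal G_i$, or certify that no strategy ensures $\mathsf{MP}\ge\mu_i$ in every $\mathcal G_i$.*

*Proof.* Subtract $\mu_i$ from the weights of $\mathcal G_i$ and rescale all weights to integers by a common factor. Apply Theorem 1 to the disjoint union of the games, starting from the union of the initial beliefs. ∎

When the $\mathcal G_i$ differ only in their weights, this is the multidimensional worst-case problem of [1], now with hidden state.

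### B. Adding an expectation

Suppose we are also given a nominal model of the adversary. It consists of an initial state and, for each state and action, a rational distribution on the corresponding transitions. Its expected mean payoff cannot be approximated [3], so we consider the expected discounted sum of a second weight function, with a rational discount factor below 1.

**Corollary 2.** *Given $\mu$ and $\varepsilon>0$, one can either certify that no strategy surely ensures $\mathsf{MP}\ge\mu$, or compute a finite-memory strategy with two properties. It surely ensures $\mathsf{MP}\ge\mu-\varepsilon$. Its expected discounted payoff is at most $\varepsilon$ below that of any strategy that surely ensures $\mathsf{MP}\ge\mu$.*

*Proof.* Take $T$ from Theorem 1 with precision $\varepsilon/W$, and let $\mathcal W=\{S:\mathrm{val}_T(S)\ge\mu-\varepsilon\}$. A strategy ensuring $\mathsf{MP}\ge\mu$ leads only to beliefs of value at least $\mu$, and these lie in $\mathcal W$.

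Choose $n$ such that the discounted payoff after step $n$ has absolute value at most $\varepsilon/2$. Consider the finitely many $n$-step strategies that surely end in a belief of $\mathcal W$. If there is none, no strategy ensures $\mu$. Otherwise take one with the best expectation over $n$ steps, and continue with a block strategy. ∎

### C. Online problems

Task systems, which supply the example of [1], also raise a different question [17], [18]: how well can a controller do compared with one that knows all requests in advance?

A *finite-state online problem* has finite sets of positions and requests, and an initial position. For each position and request it has a nonempty set of possible next positions, each with a cost in $\mathbb N$. For a request sequence $\omega$, let $\mathrm{ALG}(\omega)$ be the cost paid by a deterministic online algorithm, and let $\mathrm{OPT}(\omega)$ be the least possible cost. We consider two quantities:

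- the *regret* is the infimum of the $\rho$ for which some algorithm has $\mathrm{ALG}(\omega)\le\mathrm{OPT}(\omega)+\rho|\omega|+O(1)$;
- the *competitive ratio* is the infimum of the $\gamma$ for which some algorithm has $\mathrm{ALG}(\omega)\le\gamma\,\mathrm{OPT}(\omega)+O(1)$.

The exact threshold problem for a closely related mean-payoff notion of regret is undecidable [19].

**Corollary 3.** *The regret of a finite-state online problem can be computed to any precision. So can its competitive ratio, if all costs are positive.*

*Proof.* For rational $\gamma\ge1$, build a game whose states are pairs of an online position and an offline position. An action is a table giving a next position for each position and request. The observation is the request. The online position follows the table, while the offline position moves freely. The weight is $\gamma$ times the offline cost, minus the online cost.

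By Lemma 1, the value $V(\gamma)$ of this game is the supremum of the $\nu$ for which some algorithm has
$$\mathrm{ALG}(\omega)\le\gamma\,\mathrm{OPT}(\omega)-\nu|\omega|+O(1).$$
So the regret is $-V(1)$, and Theorem 1 applies.

If all costs are positive, then $\mathrm{OPT}(\omega)\ge|\omega|$ and the ratio is finite. If $V(\gamma)>0$, some algorithm is $\gamma$-competitive. If some algorithm is $\gamma$-competitive, then $V(\gamma+\delta)\ge\delta$ for every $\delta>0$. Compute lower bounds on $V$ with error at most $\delta/2$ at the points $1,1+\delta,1+2\delta,\dots$. The first point with a positive bound is within $2\delta$ of the ratio. ∎

## VI. Conclusions

Hidden state affects the two halves of the beyond worst-case problem differently. It makes the expected mean payoff impossible to approximate. We have shown that the worst-case mean payoff remains approximable in every game, by finite-memory strategies that can be computed. By [4], this cannot be strengthened to an exact threshold test.

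Three questions remain. Our primitive recursive upper bound is far from the EXPTIME lower bound. Lemma 1 uses the limit inferior, so the limit-superior mean payoff is not covered. Finally, a version of Theorem 2 with random moves would be a step towards optimizing an *observable* expected mean payoff under a worst-case guarantee with hidden state.
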